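\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\VV}{\mathfrak V}
\newcommand{\rr}{\mathfrak r}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
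\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Automorphisms and anti-pluricanonical blowdowns]
{Automorphisms of rational surfaces and anti-pluricanonical blowdowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every Picard number $\rho\ge 11$ we construct a complex rational surface
with an automorphism of positive entropy which has no periodic curve.
The surface dominates no surface that has both an anti-pluricanonical curve and
an infinite group of automorphisms acting faithfully on its Picard group.
Hence the question of Gizatullin, Harbourne and McMullen, in the form which
allows any infinite subgroup and any blowdown, has an affirmative answer in
Picard number $\rho$ if and only if $\rho\le 10$.
\end{abstract}
\subjclass{14J26; 14J50, 14E07, 32H50}
\keywords{automorphism, anti-pluricanonical curve, Cremona action}
\maketitle

\section{Introduction}

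This paper is about rational surfaces with infinitely many automorphisms.
Surfaces are smooth and projective, and complex unless another field is named.
Write $\Aut^*(X)$ for the image of $\Aut(X)$ in $\Aut(\Pic(X))$.
An \emph{anti-pluricanonical curve} is a member of $|-mK_X|$ for some $m\ge1$.
We consider the question of Gizatullin--Harbourne--McMullen as formulated in
\cite[Question 1.1]{Z}, following \cite[p.~409]{H2}.

\begin{question}\label{HQ}
Suppose that $X$ is rational and $\Aut^*(X)$ is infinite. Can one find a
birational morphism $X\to Y$ such that $Y$ has an anti-pluricanonical curve and
some infinite subgroup of $\Aut^*(Y)$ lifts to $X$?
\end{question}

Zhang \cite[Theorems 1.2 and 1.3]{Z} showed that the answer is yes if
$\Aut^*(X)$ has an infinite subgroup of null entropy, and in particular if it
contains $\Z\ltimes\Z$. McMullen \cite[\S12]{Mc} asked a version of the question
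in which the automorphism is given in advance. That version has a negative answer.
Bedford and Kim \cite[Theorem 4.2]{BK} found automorphisms of positive entropy
without invariant curves in Picard number $15$, and Lesieutre \cite{L} found
others in Picard number $13$.

These two results concern one automorphism, whereas Question \ref{HQ} involves
all automorphisms and all blowdowns of $X$. The difference matters: for
Lesieutre's surfaces the answer to Question \ref{HQ} is yes, since an infinite
dihedral group lifts to them from a Coble surface. Our main result controls
every blowdown.

\begin{theorem}\label{Thmain}
For every $\rho\ge11$ there is a rational surface $X$ of Picard number $\rho$
with the following two properties.
\begin{itemize}
\item[(1)] $X$ has an automorphism $g$ of positive entropy with no periodic
curve. In particular, $\Aut^*(X)$ is infinite and the pair
$(X,\langle g\rangle)$ is minimal.
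\item[(2)] If $X\to Y$ is any birational morphism and $\Aut^*(Y)$ is infinite,
then $Y$ has no anti-pluricanonical curve.
\end{itemize}
\end{theorem}

If $X$ is rational and $\rho(X)\le10$, then $|-K_X|\neq\emptyset$ by the
Riemann--Roch theorem. So the range in Theorem \ref{Thmain} is optimal.

\begin{corollary}\label{Cor}
Question \ref{HQ} has an affirmative answer for all rational surfaces of Picard
number $\rho$ if and only if $\rho\le10$. The same is true of McMullen's version
for minimal pairs.
\end{corollary}

\begin{remark}
(1) Theorem \ref{Thmain}(2) does not assume that any automorphism of $Y$ lifts
to $X$. For example, $X$ dominates no Halphen surface: see Proposition \ref{good}.

(2) By Zhang's theorem, every element of infinite order in $\Aut^*(X)$ has
positive entropy.

(3) The proof gives no explicit equations for $X$ or $g$.
\end{remark}

The construction is $p$-adic. The Weyl group $W_n$ acts on configurations of
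$n$ points of $\P^2$ by Cremona transformations \cite{DO}. For points on a
cuspidal cubic this action is linear, as exploited by Harbourne \cite{H1} and
McMullen \cite{Mc}; first order deformations of the resulting automorphisms
were studied by Grivaux \cite{Gr2}. In Section 3 we extend the action to a
$p$-adic neighbourhood of these configurations. In Section 4 we find an invariant
open subset on which (2) holds. In Sections 5 and 6 we produce a fixed point in
this subset by approximating elements of $W_n$ with flows of vector fields.
The passage from a group of transformations to a $p$-adic Lie algebra is in the
spirit of Cantat and Xie \cite{CX}.

\section{Conventions and preliminary results}

\begin{setup}{\bf Conventions.}
Fix $n\ge10$ and put $k=n-9$. A sequence of $n$ blowups $X\to\P^2$ defines a
\emph{geometric basis} $e_0,\dots,e_n$ of $\Pic(X)$, and $K=-3e_0+\sum_{i\ge1} e_i$
has $K^2=-k$. The group $W=W_n$ is generated by the reflections $s_i$ in
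$\alpha_0=e_0-e_1-e_2-e_3$ and $\alpha_i=e_i-e_{i+1}$ $(1\le i<n)$.

Regard $de_0-\sum m_ie_i\in K^\perp$ as the linear form $\sum m_it_i$ on
$V=\Q^n$. This makes $V$ the dual of $K^\perp\otimes\Q$. For $i\ge1$, the
reflection $s_i$ exchanges $t_i$ and $t_{i+1}$. With $a=(t_1+t_2+t_3)/3$, the
reflection $s_0$ subtracts $2a$ from $t_1,t_2,t_3$ and adds $a$ to the other
coordinates. Set
$$t_*=\frac1k\sum t_i,\qquad q(t)=\sum t_i^2-kt_*^2 .$$
The form $q$ is $W$-invariant, and $s_0$ adds $a$ to $t_*$. We write
$\langle\ ,\ \rangle$ for the bilinear form of $q$.

Let $F$ be the free group on $s_0,\dots,s_{n-1}$, let
$F_r=\langle s_0,\dots,s_{r-1}\rangle\le F$, and let $w_*\in W$ be the image of
$w\in F$. If $n\ge14$, let $V'\subset V$ be the orthogonal complement of the fixed
space of $W_{n-2}$. We identify $V'$ with $\Q^{n-2}$ by the first $n-2$ coordinates.
\end{setup}

We use the following known results.

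\begin{theorem}\label{known}
\begin{itemize}
\item[(1)] {\rm(\cite{Na}; see \cite[\S1]{CD})} A rational surface $Y$ with
$\Aut^*(Y)$ infinite is a blowup of $\P^2$ at $9$ or more points, possibly
infinitely near. Any two geometric bases of a surface differ by an element of
the Weyl group.
\item[(2)] {\rm(\cite{Gi}; see \cite{Gr1})} If $Y$ is rational, $K_Y^2=0$ and
$\Aut^*(Y)$ is infinite, then $Y$ has an elliptic fibration with fibres in
$|-mK_Y|$ for some $m\ge1$.
\item[(3)] {\rm(\cite{DSO})} No proper Lie subalgebra of $\so(1,n-1)$ acts
irreducibly on $\R^{1,n-1}$.
\item[(4)] {\rm(\cite{MVW}, applied to the spin group)} Suppose that the Zariski
closure of $\Gamma\le W$ contains $\SO(V)$. For almost all primes $\ell$, the
reduction of $\Gamma$ modulo $\ell$ contains the kernel $\Omega_\ell$ of the
spinor norm on $\SO(q,\F_\ell)$.
\end{itemize}
\end{theorem}

The next lemma will rule out periodic curves.

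\begin{lemma}\label{coset}
Let $\Gamma$ be as in Theorem $\ref{known}(4)$, let $w_0\in W$ have determinant
$1$, and let $M>0$. Then $w_0\Gamma$ contains an element of spectral radius $>1$
all of whose nonzero periodic vectors $\beta\in K^\perp$ satisfy $\beta^2<-M$.
\end{lemma}

\begin{proof}
Let $N$ be divisible by the orders of all roots of unity of degree $\le n$.
Take a large prime $\ell>\max(M,2N+1)$. Write $K^\perp/\ell K^\perp$ as an
orthogonal sum of nondegenerate planes, together with a $3$-dimensional space if
$n$ is odd. On the latter take a regular unipotent isometry. On each plane take
a generator of its cyclic group $\SO$, which has order $\ell\pm1$, or the square
of a generator. A generator has nontrivial spinor norm, so the direct sum can be
chosen in $w_0\Omega_\ell$. It is then the reduction of some $w\in w_0\Gamma$.

Every vector fixed by $w^N$ modulo $\ell$ is isotropic. Thus $w^N$ is not
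unipotent, and $w$ has spectral radius $>1$ by Kronecker's theorem. Its periodic
vectors therefore form a negative definite lattice. They are fixed by $w^N$, so
their squares are divisible by $\ell$.
\end{proof}

\begin{definition}
Let $p>n$ be a prime and $0\ne\bar t\in\F_p^n$. Apply the letters of the reduced
word $w\in F$ to $\bar t$ one after another. We call $w$ \emph{admissible} if each
letter $s_i^{\pm1}$ is applied to a vector at which $\alpha_i\neq0$. The admissible
$w$ with $w_*\bar t\in\F_p^*\bar t$ form a group $G$. If $n\ge14$, put
$G'=G\cap F_{n-2}$.
\end{definition}

\begin{lemma}\label{tbar}
For every large $p$ there is an isotropic $\bar t\ne0$ such that:
\begin{itemize}
\item[(1)] $G\cap F_9$ has finite index in $F_9$;
\item[(2)] the Zariski closure of $G_*$ contains $\SO(V)$ and, if $n\ge14$,
that of $G'_*$ contains $\SO(V')$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f=3e_0-e_1-\dots-e_9$ and let $E_9$ be the span of
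$\alpha_0,\dots,\alpha_8$. Modulo $f$, the roots of $W_9$ are the forms $t_a-t_b$
and $\pm(t_a+t_b+t_c)$ with distinct indices $\le9$. We choose words
$v_1=1,v_2,\dots,v_r$, and put $f_j=f\circ v_{j*}$.

If $n=10$, take $r=2$ and $f_2=4e_0-2e_1-e_2-\dots-e_9-2e_{10}$. Then
$\Z f_1+\Z f_2$ is primitive and $f_1\cdot f_2=2$, so its rational span contains no root.

If $n\ge11$, take words in transpositions such that $f_j=\sum_{i\in J_j}t_i$. Here
$J_1=\{1,\dots,9\}$. The set $J_2$ is $\{1,\dots,7,10,11\}$ for odd $n$ and
$\{1,\dots,6,10,11,12\}$ for even $n$. Each later $J_j$ consists of $1,\dots,7$ and
the next two unused indices, until $n$ is reached. Every $J_j$ has two indices
lying in no other. So a nonzero combination of the $f_j$ involves at least four
coordinates.

Let $L\subset V$ be the common kernel of the $f_j$. In both cases, the roots met
in applying the words $v_j$ are nonzero on $L$, and so are the forms
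$\alpha\circ v_{j*}$ for the roots $\alpha$ of $W_9$. They define finitely many
hyperplanes of $L$. Since $q|_L$ is definite of rank $\ge3$, for large $p$ there is
an isotropic $\bar t\in L(\F_p)$ outside these hyperplanes. Then $G$ contains
$v_j^{-1}wv_j$ for every $w\in F_9$ fixing $v_{j*}\bar t$. This proves (1).

The group $W_9$ contains the translations $\exp(f\wedge\beta)$, $\beta\in E_9$, where
$(f\wedge\beta)(x)=(x\cdot f)\beta-(x\cdot\beta)f$. So the Lie algebra of the Zariski
closure of $G_*$ contains $f_j\wedge\beta$ for all $\beta\in v_{j*}^{-1}E_9$.
Let $S\subset K^\perp\otimes\R$ be invariant under these operators. If $S$ is not
orthogonal to $f_j$, then it contains $v_{j*}^{-1}E_9$, and so is orthogonal to no
other $f_i$. These lattices span the whole space, so $S$ is the whole space.
If $S$ is orthogonal to every $f_j$, the same argument applies to $S^\perp$, and $S=0$.
Now apply Theorem \ref{known}(3). For $G'$ use $J_1,\dots,J_{r-1}$, which cover
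$\{1,\dots,n-2\}$.
\end{proof}

\begin{setup}\label{Assump}{\bf Assumption.}
From now on $p>n$ and $\bar t$ are as in Lemma \ref{tbar}. We choose $p$ so that
$p\equiv1\pmod5$, the number $-k(k-2)$ is a square in $\Q_p$, and the reduction of
$W$ contains $\Omega_p$. We fix an embedding $\Q_p\subset\C$ and extend the
scalars of $V$ and $V'$ to $\Q_p$.
\end{setup}

\section{The Cremona action near a cuspidal cubic}

Let $C$ be the cubic $y=x^3$, whose cusp is at infinity. Put
$A=\Z_p[t_1,\dots,t_n][[c_7,\dots,c_{n-1}]]$ and $I=(c_7,\dots,c_{n-1})$, and let
$$\varphi(x)=x^3+\sum_{m=7}^{n-1}c_m(x-t_1)\cdots(x-t_m).$$
Let $\TT=\Z_p^n\times(p^2\Z_p)^{n-7}$. For $z=(t,c)\in\TT$, blow up successively the
points with abscissae $t_1,\dots,t_n$ on the curve $y=\varphi(x)$ and its strict
transforms. We obtain a surface $X_z$ over $\Q_p$ with a geometric basis. The same
construction gives a smooth model over $\Z_p$. Modulo $p^2$ it is a blowup at
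smooth points of $C$.

The map $(x,y)\mapsto(\delta x,\delta^3y)$ induces the \emph{scaling}
$\delta\cdot(t,c)=(\delta t,(\delta^{3-m}c_m))$. For $\delta\in\Z_p^*$ it gives an
isomorphism $X_z\cong X_{\delta\cdot z}$ preserving the bases.

Square brackets denote divided differences, so that
$c_m=(\varphi-x^3)[t_1,\dots,t_{m+1}]$. For a polynomial $P$ of degree $\le k+1$ put
\begin{equation}\label{U}
U(P)=\bigl(P\cdot(\varphi-x^3)\bigr)[t_1,\dots,t_n]
=\sum_i\frac{P(t_i)\,(\varphi(t_i)-t_i^3)}{\prod_{j\ne i}(t_i-t_j)},
\end{equation}
and define
$$u_m=U\bigl((x-t_*)^{n-4-m}\bigr)\qquad(4\le m\le n-4).$$
Then $u_m-c_{m+3}$ is a $\Z_p[t]$-linear combination of the $c_l$ with $l>m+3$.
So $(t,u)$ are also coordinates, and scaling multiplies $u_m$ by $\delta^{-m}$.

\begin{lemma}\label{action}
The group $F$ acts on $\TT$ by maps with components in $A$ which commute with
scaling and have the following properties.
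\begin{itemize}
\item[(1)] If $w(t,u)=(\tilde t,\tilde u)$, then $\tilde t\equiv w_*t \bmod I$ and
$\tilde u\equiv u\bmod I^2$.
\item[(2)] For $r\ge9$, the group $F_r$ transforms $t_1,\dots,t_r,c_7,\dots,c_{r-1}$
among themselves. On the locus $c_7=\dots=c_{r-1}=0$ it moves the last $n-r$ points
by products of quadratic maps. These maps depend only on $t_1,\dots,t_r$ and
preserve $C$ and the form $dx\wedge dy/(y-x^3)$.
\item[(3)] Let $z=(t,c)\in\TT$. If $\alpha_i(t)=0$, then $\alpha_i$ is effective on
$X_z$. Otherwise $X_{s_iz}$ is isomorphic to $X_z$ with its basis changed by $s_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that a plane transformation takes $(x,\varphi(x))$ to $(\tilde x,\tilde y)$,
where $\tilde x,\tilde y\in\Z_p[t,x][[c]]$ are congruent to $x+a$ and $(x+a)^3$ modulo $I$.
Then $\tilde y=\psi(\tilde x)$ with $\psi\equiv x^3$. Given new abscissae $\tilde t_i$
such that $\psi-x^3$ vanishes at the first seven, we put
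$\tilde c_m=(\psi-x^3)[\tilde t_1,\dots,\tilde t_{m+1}]\in I$. The resulting polynomial
$\tilde\varphi$ is congruent to $\psi$ modulo $\prod(x-\tilde t_i)$. So the two graphs
define the same points, including the infinitely near ones.

\emph{Transpositions.} For $i\ne0,7$ we exchange $t_i$ and $t_{i+1}$ and keep the curve.
For $i=7$ we also apply a projective map
$$(x,y)\mapsto\Bigl(\frac{x+g_1+g_2y}{1+g_3x+g_4y},\
\frac{y+g_5+g_6x+g_7y}{1+g_3x+g_4y}\Bigr),\qquad g_j\in I.$$
To first order it adds $g_5+g_6x-3g_1x^2+g_7x^3+2g_3x^4-3g_2x^5+2g_4x^6$ to $\varphi$.
By Hensel's lemma, a unique choice of the $g_j$ makes the first seven divided
differences of $\psi-x^3$ vanish. This choice depends only on the first eight points,
and it is zero if $c_7=0$. Adding a polynomial of degree $\le6$ to $\varphi$ does not
change \eqref{U}, so (1) holds. Assertion (3) is clear.

\emph{The generator $s_0$.} Let $\pi=(x-t_1)(x-t_2)(x-t_3)$ and $a=(t_1+t_2+t_3)/3$.
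The polynomials $\pi$, $(x+a)\pi$ and $(x+a)^3\pi$ have no term in $x^5$. So they are the
restrictions to $C$ of unique conics. These conics define a quadratic map $\sigma$
based at the first three points, which acts on $C$ by $x\mapsto x+a$. It preserves
$dx\wedge dy/(y-x^3)$, as one sees from the residue along $C$. If $a=0$, then $\sigma$ is the
identity.

On $y=\varphi(x)$ the three conics are still divisible by $\pi$, so the first paragraph
applies. Put $\tilde t_i=t_i-2a$ for $i\le3$ and $\tilde t_i=\tilde x(t_i)$ for $i\ge4$.
Let $\{i,j,l\}=\{1,2,3\}$. The line through the points $j$ and $l$ meets the graph again at
a root of $\varphi[x,t_j,t_l]\equiv x+t_j+t_l$, and $\sigma$ contracts this line to the
point of $C$ with abscissa $\tilde t_i$. Hence $\psi-x^3$ vanishes at
$\tilde t_1,\tilde t_2,\tilde t_3$. It also vanishes at $\tilde t_4,\dots,\tilde t_7$,
since $\sigma$ preserves $C$. This defines $s_0$.

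The pullback under $\sigma$ of the equation of $C$ is the product of that equation and
the three contracted lines. Therefore, for $i\ge4$,
$$\frac{\psi(\tilde t_i)-\tilde t_i^{\,3}}{\prod_{j\le3}(\tilde t_i-\tilde t_j)}
\equiv\kappa\,\frac{\varphi(t_i)-t_i^3}{\prod_{j\le3}(t_i-t_j)}\pmod{I^2},$$
with $\kappa$ a rational function of $t_1,t_2,t_3$. By \eqref{U},
$\tilde u_m\equiv\kappa u_m$. So $\kappa$ is a polynomial invariant under scaling, hence a
constant. Setting $a=0$ gives $\kappa=1$. This proves (1).

If $a=0$ at $z$, the first three points are collinear and $\alpha_0$ is effective.
If $a\ne0$, then $\sigma$ identifies the blowup of $\P^2$ at the points $t_1,t_2,t_3$ of
$C$ with the blowup at $\tilde t_1,\tilde t_2,\tilde t_3$, and changes the basis by $s_0$.
It identifies the strict transforms of the two graphs over the unit disc, and hence the
remaining centres. This proves (3).

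By (1), each generator induces an automorphism of $\operatorname{gr}_IA$, hence of $A$.
So we obtain an action of $F$, and (2) holds by construction.
\end{proof}

\section{Anti-pluricanonical curves on blowdowns}

Put $\|u\|=\max_m|u_m|$. We call $z\in\TT$ \emph{good} if
$$|u_5|>\|u\|^2\qquad\text{and}\qquad |u_5|>|u_m|\quad\text{for all }m>5.$$
By Lemma \ref{action}(1), the set of good points is $F$-invariant.

\begin{proposition}\label{good}
Let $z$ be good, and let $X_z\otimes\C\to Y$ be a birational morphism to a blowup $Y$ of
$\P^2$. Then we have:
\begin{itemize}
\item[(1)] If $K_Y^2=0$, then no system $|-mK_Y|$ defines a fibration.
\item[(2)] If $K_Y^2<0$, then $Y$ has no anti-pluricanonical curve.
\end{itemize}
Consequently $X_z\otimes\C$ has property $(2)$ of Theorem $\ref{Thmain}$.
\end{proposition}

\begin{proof}
The last assertion follows from (1), (2) and Theorem \ref{known}(1),(2).

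\emph{Step 1: reduction to the standard blowdown.}
We claim that $X_z$ with any geometric basis $e'$ is isomorphic to some $X_{vz}$, $v\in F$,
with its standard basis. Write $e'=w(e)$ with $w\in W$, and induct on the length of $w$.
If $w\neq1$, choose $i$ with $s_iw$ shorter than $w$. Then $\alpha_i$ is a negative root
with respect to $e'$. So either $e'_0\cdot\alpha_i<0$, or $\alpha_i=e'_j-e'_l$ with $j>l$.
In neither case is $\alpha_i$ effective. By Lemma \ref{action}(3) we may replace $(z,w)$ by
$(s_iz,s_iw)$, which proves the claim.

So we may assume that $Y=Y_r$ is the blowup of the first $r$ points. Anti-pluricanonical
curves push forward, so it suffices to treat $Y_9$ and $Y_{10}$.

\emph{Step 2: $|-K_{Y_{10}}|=\emptyset$.}
There is a basis of the cubics whose restrictions to $y=\varphi(x)$ are $\varphi-x^3$ and
nine polynomials congruent to $1,x,\dots,x^7,x^9$ modulo $I$. Let $\Psi$ be the determinant
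of their divided differences $[t_1,\dots,t_j]$, $1\le j\le10$. A cubic passes through the
first ten points if and only if $\Psi(z)=0$. Put $f=t_1+\dots+t_9$. Modulo $I^2$,
$$\pm\Psi\equiv c_8-fc_9=U\Bigl((x-f-t_{10})\prod_{i>10}(x-t_i)\Bigr).$$
The argument of $U$ is monic of degree $k$. So the right side is $u_5$ plus a
$\Z_p[t]$-linear combination of the $u_m$ with $m>5$. Since $z$ is good,
$|\Psi(z)|=|u_5|\neq0$.

\emph{Step 3: the normal bundle on $Y_9$.}
By Step 2 and the Riemann--Roch theorem, $|-K_{Y_9}|$ has exactly one member $D$. Hence
$N=\OO_D(D)$ is nontrivial. We show that $N$ has infinite order.

Let $\DD$ be the closure of $D$ in the model over $\Z_p$. Its special fibre $\bar D$ is
anticanonical, so $h^0(\OO_{\bar D})=h^1(\OO_{\bar D})=1$. Let $\Pi$ be the kernel of
$\Pic(\DD)\to\Pic(\bar D)$. The logarithm and Grothendieck's existence theorem give
$\Pi\cong H^1(\DD,p\OO_\DD)\cong\Z_p$. Moreover $\Pi$ injects into $\Pic(D)$. Indeed, a bundle
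which is trivial on both fibres has constant $h^0$, so a nowhere vanishing section on
$\bar D$ lifts. We extend $N$ to $\DD$ by restricting the relative anticanonical bundle.
It suffices to find a power of $N$ in $\Pi\setminus\{0\}$.

If $p\mid f$, the anticanonical system of the special fibre is a pencil without base points.
So $N$ is trivial on $\bar D$, and $N\in\Pi\setminus\{0\}$. If $p\nmid f$, that system has
a single member, so $\DD$ agrees with $C$ modulo $p^2$. In $\Pic^0(C)(\Z/p^2)=\Z/p^2$ the
class of $N$ is $\pm f$, which has order $p^2$. So $N^p\in\Pi\setminus\{0\}$.

It follows that no member of any $|-mK_{Y_9}|$ is disjoint from $D$. This proves (1).

\emph{Step 4.}
Suppose that $|-mK_{Y_{10}}|$ has a member, which we may take over $\Q_p$. Let $R$ be one of
its geometric components. On the special fibre, $C$ is an irreducible anticanonical curve
with $C^2=-1$, so $|-mK|=\{mC\}$ there. Thus $R$ specializes to $bC$ for some $b\geq1$,
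and $R\sim-bK_{Y_{10}}$. Since $0\le p_a(R)=1-b(b-1)/2$, we have $b\le2$. By Step 2, $b=2$.
The image of $R$ on $Y_9$ is then an irreducible member of $|-2K_{Y_9}|$. It is not a
component of $D$ and has zero intersection with $D$, so it is disjoint from $D$.
This contradicts Step 3.
\end{proof}

\section{Vector fields attached to admissible words}

Let $\VV$ be the $\Q_p$-space of vector fields
$$D=b(t,u)\,\partial_t+Q(t,u)\,\partial_u$$
which commute with scaling, where $b$ is linear in $u$, $Q$ is quadratic in $u$, and both are
polynomial in $t$. Scaling determines the degrees in $t$, so $\VV$ has finite dimension.
The group $\Or(V)$ acts on $\VV$ through its action on $t$.

By Lemma \ref{action}(1), each $w\in F$ has the form $(\mathrm{id}+D_w)\circ w_*$ with
$D_w\in\VV$, up to terms in $I^2$ in the coordinates $t$ and terms in $I^3$ in the
coordinates $u$. The \emph{jet} $w\mapsto(D_w,w_*)$ is a homomorphism
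$F\to\VV\rtimes\Or(V)$ with integral values. Let $H$ and $H'$ be the closures of the images
of $G$ and $G'$. They are compact $p$-adic Lie groups. Let $\rr$ and $\rr'$ be the
$\Q_p$-spans of $H\cap\VV$ and $H'\cap\VV$.

\begin{lemma}\label{Lie}
\begin{itemize}
\item[(1)] The Lie algebra of $H$ maps onto $\so(V)$. The space $\rr$ is $\SO(V)$-stable, and
$\rr'$ is $\SO(V')$-stable.
\item[(2)] Let $\mathfrak s\subset\VV$ be a $W_9$-stable subspace containing $\rr$ or $\rr'$.
Then there is an $E\in\VV$ with $D_w\equiv E-w_*E\bmod\mathfrak s$ for all $w\in F_9$.
\end{itemize}
\end{lemma}

\begin{proof}
We treat $H$; the argument for $H'$ is the same. The image of $H$ in $\Or(V)$ is infinite.
Its Lie algebra is therefore nonzero, and is an ideal of $\so(V)$ by Lemma \ref{tbar}(2).
The space $\rr$ is stable under $G_*$, hence under its Zariski closure. This proves (1).

The group $H$ acts affinely on $\VV/\rr$, by $(D,\gamma)E=D+\gamma E$, and this action factors
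through the image of $H$ in $\Or(V)$. By Whitehead's lemma $\so(V)$ has a fixed point, so an
open subgroup of $H$ has one. By Lemma \ref{tbar}(1), $F_9$ has a finite orbit in
$\VV/\mathfrak s$. Take for $E$ a lift of the barycentre of this orbit.
\end{proof}

The next lemma will be used for $n\le13$. For $D\in\VV$, let $b_D(t)\in V$ be the coefficient
of $u_5$ in $b$, and let $a_D(t)$ be the coefficient of $u_5^2\,\partial_{u_5}$.

\begin{lemma}\label{small}
Let $t,t^\vee\in V$ be isotropic with $\langle t,t^\vee\rangle=1$. Then
$a_D(t)+5\langle b_D(t),t^\vee\rangle\neq0$ for some $D\in\rr$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{Lie}(1) and Witt's theorem, the expression vanishes for all
$D\in\rr$ and all such pairs over $\overline{\Q}_p$. For fixed $t$, the possible $t^\vee$ span
the whole space. So $\rr$ lies in the $\Or(V)$-stable space $\mathfrak s$ of those $D$ for
which $b_D(t)$ is proportional to $t$ at every isotropic $t$ over $\overline{\Q}_p$. Take $E$
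as in Lemma \ref{Lie}(2).

Let $\omega$ be a primitive cube root of unity. Consider the isotropic vector $t$ whose first
nine coordinates are the entries of
$$\begin{pmatrix}1&-1&0\\ \omega&-\omega&0\\ \omega^2&-\omega^2&0\end{pmatrix}$$
and whose other coordinates are zero. For a row or column $L=\{i,j,l\}$ put
$\Delta_L=\varphi[t_i,t_j,t_l]\in A$. Modulo $I$ this is the root $\alpha_L=t_i+t_j+t_l$, which
vanishes at $t$. Let $\delta_L$ be the value of $\partial\Delta_L/\partial u_5$ at $(t,0)$.

The function $\Delta_L$ is the determinant of three points divided by the Vandermonde
determinant of their abscissae. So transpositions permute such functions up to factors in
$1+I$. Also $s_0$ changes the sign of $\Delta_{\{1,2,3\}}=t_1+t_2+t_3$. Hence a conjugate
$w\in F_9$ of $s_0$ acts on $V$ as the reflection in $\alpha_L$ and satisfies
$\Delta_L\circ w\in-(1+I)\Delta_L$. Differentiating in $u_5$ at $(t,0)$ gives
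$$\alpha_L(b_{D_w}(t))=-2\delta_L.$$
On the other hand, $b_{D_w}(t)\equiv b_E(t)-w_*b_E(t)$ modulo $t$. So
$\delta_L=-\alpha_L(b_E(t))$. Therefore the sum of the $\delta_L$ over the rows equals their
sum over the columns.

Now $\partial\varphi/\partial u_5$ is a monic polynomial of degree $8$ in $x$. The divided
difference $x^m[t_i,t_j,t_l]$ is the coefficient of $T^{m-2}$ in
$\prod_{r\in L}(1-t_rT)^{-1}$. These series sum to $3/(1-T^6)$ over the rows and to
$1+2/(1-T^6)$ over the columns. The difference is $T^6+T^{12}+\cdots$. So the two sums of the
$\delta_L$ differ by $1$, a contradiction.
\end{proof}

\begin{definition}
Let $\eta=t\,\partial_t-\sum mu_m\partial_{u_m}$ be the generator of scaling, and let $\xi$ be
a vector field commuting with $\eta$. A point $z=(t,u)$ with $t\ne0$ is an \emph{equilibrium}
of $\xi$ if $\xi(z)=\mu\eta(z)$ for some $\mu$. It is \emph{nondegenerate} if the derivative of
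$\xi-\mu\eta$ at $z$ is invertible on the tangent space modulo $\eta(z)$.
\end{definition}

We regard $B\in\so(V)$ as the vector field $Bt\,\partial_t$.

\begin{lemma}\label{large}
Suppose that $n\ge14$. There are $B\in\so(V)$ and $D\in\rr$ such that $B+D$ has a
nondegenerate equilibrium $(t,u)$ over $\Q_p$ with $q(t)=0$ and $u_5\ne0$.
\end{lemma}

\begin{proof}
\emph{Step 1: coordinates.}
Let $t',t'_*,q',u'$ be the quantities attached to the first $n-2$ points. Put
$$x_1=t_{n-1}-t'_*,\quad x_2=t_n-t'_*,\quad h_1=U(x-t_n),\quad h_2=U(x-t_{n-1}).$$
Then $t_*=t'_*+(x_1+x_2)/k$ and
\begin{equation}\label{q}
q(t)=q'(t')+x_1^2+x_2^2-(x_1+x_2)^2/k .
\end{equation}
The $u'_m$ are values of $U$ on multiples of $(x-t_{n-1})(x-t_n)$. So the $u'_m$ and $h_j$ are
linear in $u$, with coefficients polynomial in $x_1,x_2$. Where $x_1\neq x_2$, the functions
$(t',u',x_1,h_1,x_2,h_2)$ are coordinates, and $\Or(V')$ acts on $t'$ alone.

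On the locus $u'=0$, the pairs $(x_j,h_j)$ are the last two points written in the plane
coordinates $x-t'_*$ and $h=(y-x^3)/\prod_{i\le n-2}(x-t_i)$. We write $x$ again for $x-t'_*$.
By Lemma \ref{action}(1),(2), each $w\in F_{n-2}$ moves both points by one map which preserves
$dx\wedge dh/h$. This map therefore has the form
$$(x,h)\mapsto\bigl(x+h\Theta(x)+O(h^2),\ h-h^2\Theta'(x)+O(h^3)\bigr),$$
where $\Theta$ is a polynomial depending on $t'$ and $\Theta'=d\Theta/dx$. These are linear
conditions on $D_w$, so they pass to $\rr'$. Thus each $D\in\rr'$ projects to a vector field
in $(t',u')$, and on $u'=0$ it equals
\begin{equation}\label{field}
\sum_{j=1,2}\bigl(h_j\Theta(x_j)\,\partial_{x_j}-h_j^2\Theta'(x_j)\,\partial_{h_j}\bigr),
\qquad\Theta=\Theta_{D,t'}.
\end{equation}

\emph{Step 2: the available polynomials.}
By Lemma \ref{Lie}(1), the span of $\{\Theta_{D,t'}:D\in\rr'\}$ over $\overline{\Q}_p$ is the
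same for all isotropic $t'\ne0$. We claim that it contains the space $\PP$ of polynomials of
degree $\le k-2$ with no term in $x^{k-3}$.

Choose any $t_{10},\dots,t_{n-2}\in\overline{\Q}_p$ with sum zero. Then choose $t_1,\dots,t_9$
general subject to
$$t_1+\dots+t_9=0,\qquad t_1+t_2=t_3+t_4,\qquad q'(t')=0.$$
No root of $W_9$ vanishes at $t'$. The first nine points are the base points of a pencil spanned
by $C$ and a cubic $S$ with $S(x,x^3)=\prod_{i\le9}(x-t_i)$. Their blowup is an elliptic surface
with irreducible fibres.

Let $\tau$ be the fibrewise translation by $e_1+e_2-e_3-e_4$. This class has square $-4$, so a
section and its translate have intersection number $1$. The class is trivial on $C$, so they
meet on $C$, transversally. Hence $\tau$ fixes $C$ pointwise, and to first order along $C$ it
adds $\kappa(y-x^3)/S$ to $x$, with $\kappa\ne0$.

Choose $w\in F_9$ inducing the same change of basis as $\tau$. Its product of quadratic maps
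differs from $\tau$ by a projective map preserving $C$ and $dx|_C$, which is the identity. So
$w_*t'=t'$, and the polynomial $\Theta$ of $w$ at $t'$ is
$$\kappa\prod_{i=10}^{n-2}(x-t_i).$$
Apply Lemma \ref{Lie}(2) to the $\Or(V')$-span $\mathfrak s$ of $\rr'$. It yields the same
polynomials as $\rr'$, because $\SO(V')$ is transitive on nonzero isotropic vectors. Since
$w_*$ fixes $t'$ and the $x_j$, the $x_j$-components of $E-w_*E$ vanish over $t'$. So the
displayed polynomial lies in our span. Such polynomials span $\PP$, and the claim follows.

\emph{Step 3: the equilibrium.}
Take an isotropic $t'\neq0$ in $V'$ and a dual isotropic vector. Let $B\in\so(V')$ act on these
by $1$ and $-1$, and by $0$ on their orthogonal complement. Let $x_1,x_2$ be the roots of
$x^2-kx+k(k-1)/2$. They lie in $\Q_p$ by \ref{Assump}, they are irrational, and $q(t)=0$ by
\eqref{q}. Put $\nu=n-5$, so that $\eta(h_j)=-\nu h_j$.

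Suppose that $\Theta\in\PP$ is defined over $\Q_p$ and satisfies:
\begin{itemize}
\item[(a)] $x_1$ and $x_2$ are simple roots of $R=\nu\Theta-x\Theta'$;
\item[(b)] $x(x-1)^k/\Theta(x)$ takes distinct finite values at $x_1$ and $x_2$.
\end{itemize}
Choose $D\in\rr'$ with $\Theta_{D,t'}=\Theta$, and put $u'=0$ and $h_j=x_j/\Theta(x_j)$.
By \eqref{field}, this point is a zero of $B+D-\eta$.

The derivative at this zero is block triangular. On $V'/\Q_pt'$ it is $B-1$, and on $u'_m$ it is
multiplication by $m$. On $(x_j,h_j)$ it is
$$\begin{pmatrix}\nu-1&\Theta(x_j)\\-h_j^2\Theta''(x_j)&-\nu\end{pmatrix},$$
with determinant $-h_jR'(x_j)\neq0$. So the equilibrium is nondegenerate. By \eqref{U} and (b),
$$u_5=\frac{h_1(x_1-1)^k-h_2(x_2-1)^k}{x_1-x_2}\neq0.$$

\emph{Step 4: the choice of $\Theta$.}
The map $\Theta\mapsto R$ is an automorphism of $\PP$. Suppose first that $k\ge6$. Then the values
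and first derivatives of $\Theta\in\PP$ at $x_1,x_2$ can be prescribed freely. For $k\ge7$ this
holds because $\PP$ contains all cubics. For $k=6$ it holds because $\dim\PP=4$ and
$(x-x_1)^2(x-x_2)^2\notin\PP$. So on the linear space defined by $R(x_1)=R(x_2)=0$, the values
$\Theta(x_1),\Theta(x_2)$ are arbitrary, and a general member satisfies (b). A general member also
satisfies (a), since $R=(x-x_1)(x-x_2)$ occurs.

If $k=5$, take $\Theta=x^3/6-15x/8+50/9$. Then $R=(x^2-5x+10)(x+5)$, which gives (a).
Modulo $x^2-5x+10$ we have
$$\Theta\equiv\tfrac5{72}(9x-40),\qquad x(x-1)^5\equiv-18(7x-25).$$
These linear polynomials are not proportional, which gives (b).
\end{proof}

\section{Fixed points; proof of Theorem \ref{Thmain}}

Let $\gamma\in\SO(V)$ have finite order, and let $\zeta\in\Z_p$ be a root of unity. The map
$\tilde\gamma(t,u)=\zeta^{-1}\cdot(\gamma t,u)$ is linear of finite order. Let $\Phi$ be its fixed
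space and $\pr$ the $\tilde\gamma$-invariant projection onto $\Phi$.

\begin{lemma}\label{data}
There are such $\gamma$ and $\zeta$, an element $(D,\gamma)\in H$ and a $B\in\so(V)$ with the
following property. The vector field $\pr\circ(B+D)$ on $\Phi$ has a nondegenerate equilibrium
$z^0=(t^0,u^0)$ with coordinates in $\Z_p$, such that $t^0$ reduces to $\bar t$ and
$|u^0_5|>|u^0_m|$ for all $m>5$.
\end{lemma}

\begin{proof}
For $\theta\in\Q_p^*$, nondegenerate equilibria are preserved if we replace $(B,D,u)$ by
$(\theta B,D,\theta u)$ or by $(B,\theta D,u/\theta)$. By the first substitution, we need not
check that $u^0$ is integral.

\emph{Case $n\ge14$.} Take $\gamma=1$ and $\zeta=1$, and start from Lemma \ref{large}. Lift
$\bar t$ to an isotropic $t^0\in\Z_p^n$. For any $\theta\in\Q_p^*$, some element of $\SO(V)$ takes
$t$ to $\theta t^0$. Transport $B$ and $D$ by this element, as Lemma \ref{Lie}(1) allows, and
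scale the equilibrium by $\theta^{-1}$. It becomes $(t^0,(\theta^mu_m))$. Since $u_5\ne0$, the
required inequalities hold for small $\theta$. Finally, the second substitution brings $D$ into
$H\cap\VV$.

\emph{Case $10\le n\le13$.} Let $\zeta$ be a primitive fifth root of unity. The group $\Omega_p$
is transitive on nonzero isotropic vectors, so some word $v$ satisfies $v_*\bar t=\zeta\bar t$.
Delete every letter $s_i^{\pm1}$ which is applied at a zero of $\alpha_i$. Such a letter does not
move the vector, so we may assume that $v\in G$. Put
$$\gamma=\lim_{j\to\infty}v_*^{6p^{j!}}.$$
This element lies in the image of $H$, has determinant $1$ and finite order prime to $p$, and
satisfies $\gamma\bar t=\zeta\bar t$. So its $\zeta$-eigenspace $\Lambda$ contains a lift
$\lambda_1$ of $\bar t$.

The space $\Lambda$ is totally isotropic. Complete $\lambda_1$ to a basis $(\lambda_i)$ of
$\Lambda$, and let $(\lambda_i^\vee)$ be the dual basis of the $\zeta^{-1}$-eigenspace. Since
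$n-4\le9$, the space $\Phi$ is the sum of $\Lambda$ and the $u_5$-axis. Choose $(D,\gamma)\in H$.
By Lemma \ref{small}, after adding an element of $H\cap\VV$ to $D$ we have
\begin{equation}\label{nonzero}
a_D(\lambda_1)+5\langle b_D(\lambda_1),\lambda_1^\vee\rangle\neq0 .
\end{equation}
Choose $B\in\so(V)$ with $B\lambda_1=\theta\lambda_1$ and $B\lambda_i=\lambda_i$ for $i\ge2$.
Write $t=\lambda_1+\sum_{i\ge2}r_i\lambda_i$ and
$\mu=\theta+u_5\langle b_D(t),\lambda_1^\vee\rangle$. The equilibria on $\Phi$ of this form with
$u_5\ne0$ are the solutions of
$$(1-\mu)r_i+u_5\langle b_D(t),\lambda_i^\vee\rangle=0\quad(i\ge2),\qquad u_5a_D(t)+5\mu=0.$$
For $\theta=0$ this system has the solution $r=0$, $u_5=0$, and its Jacobian there is invertible
by \eqref{nonzero}. For small $\theta\ne0$ it has a nearby solution with invertible Jacobian.
The last equation forces $u_5\ne0$. This is the required equilibrium.
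\end{proof}

\begin{proposition}\label{fixed}
There is a coset of a finite index subgroup of $G$ all of whose elements $w$ have the following
properties: $\det w_*=1$, and $wz=\delta\cdot z$ for some $\delta\in\Z_p^*$ and some good
$z=(t,u)$ with $t$ reducing to $\bar t$.
\end{proposition}

\begin{proof}
Take the data of Lemma \ref{data} and put $\xi=B+D$. Lift $B$ to an element $\tilde B$ of the Lie
algebra of $H$. Let $\varepsilon$ be a high power of $p$. The words $w\in G$ whose jet is congruent
modulo $\varepsilon^2$ to $\exp(\varepsilon\tilde B)\,(D,\gamma)\in H$ form a coset of a subgroup of
finite index, and they satisfy $\det w_*=1$.

In the coordinates $(t,u/\varepsilon)$, such a word has the form
$$w=\bigl(\mathrm{id}+\varepsilon\xi+O(\varepsilon^2)\bigr)\circ\gamma .$$
Here $O(\varepsilon^2)$ denotes convergent power series on the unit polydisc whose coefficients are
bounded by a constant times $|\varepsilon|^2$. The constant is independent of $w$ and
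$\varepsilon$, because the terms not recorded by the jet lie in $I^2$ for $t$ and in $I^3$ for $u$,
and have coefficients in $\Z_p$.

We solve $wz=\zeta(1+\varepsilon\mu)\cdot z$ for $(z,\mu)$, keeping one nonzero coordinate of $t^0$
fixed. Scale both sides by $\zeta^{-1}$, split the equation according to $\pr$, and divide its
$\Phi$-component by $\varepsilon$. It becomes
$$(\tilde\gamma-1)z=O(\varepsilon),\qquad
\pr\bigl(\xi(\tilde\gamma z)-\mu\eta(z)\bigr)=O(\varepsilon).$$
Without the error terms, $z^0$ gives a solution. The Jacobian there is invertible, since
$\tilde\gamma-1$ is invertible on $\ker\pr$ and the equilibrium is nondegenerate. By Hensel's lemma,
for small $\varepsilon$ there is a solution $z=z^0+O(\varepsilon)$. In the original coordinates,
$t=t^0+O(\varepsilon)$ and $u=\varepsilon u^0+O(\varepsilon^2)$. For small $\varepsilon$ this point
lies in $\TT$ and is good.
\end{proof}

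\begin{setup}{\bf Proof of Theorem \ref{Thmain}.}
Put $n=\rho-1$. By Lemmas \ref{tbar}(2) and \ref{coset}, the coset in Proposition \ref{fixed}
contains a word $w$ such that $w_*$ has spectral radius $>1$ and every nonzero periodic vector
$\beta\in K^\perp$ satisfies $\beta^2<-k^3-2k^2$. Let $z$ be the corresponding good point, and put
$X=X_z\otimes\C$. Property (2) holds by Proposition \ref{good}.

Since $w$ is admissible, each of its letters $s_i^{\pm1}$ joins two points of $\TT$ at which
$\alpha_i$ is a unit. Lemma \ref{action}(3) gives isomorphisms
$$X_z\cong X_{wz}=X_{\delta\cdot z}\cong X_z .$$
Their composite is an automorphism $g$ which acts on $\Pic(X)$ as $w_*^{\pm1}$. So $g$ has positive
entropy.

Suppose that $R$ is an irreducible $g$-periodic curve, and put $m=K_X\cdot R$. The class
$\beta=kR+mK_X$ is periodic and lies in $K_X^\perp$. By adjunction $R^2\ge-2-m$, so
$$\beta^2=k^2R^2+km^2\ge k(m^2-km-2k)\ge-k^3-2k^2.$$
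Hence $\beta=0$. Since $X$ is rational, this forces $m>0$, and $kR$ is an anti-pluricanonical curve.
This contradicts property (2) with $Y=X$. So (1) holds, and the theorem is proved. \qed
\end{setup}

We have not determined the full automorphism groups of these surfaces. In particular, the
following case of Question \ref{HQ} is not settled here.

\begin{question}
Does Question \ref{HQ} have an affirmative answer when $\Aut(X)$ contains a non-abelian free group?
\end{question}

\end{document}
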